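# Smoothness for the degenerate Monge–Ampère equation with an arbitrary smooth right-hand side

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, in every dimension, that a strictly convex $C^{1,1}$ solution of $\det D^2u=K(x,u,Du)$ is $C^\infty$ if $n-1$ eigenvalues of its Hessian are bounded below. The function $K$ is only assumed to be smooth and nonnegative. Neither strict convexity nor the eigenvalue condition can be dropped. We also prove the corresponding result for the Weyl problem with nonnegative curvature.

## 1. Introduction

Consider convex solutions of
$$\det D^2u=K(x,u,Du),\qquad K\in C^\infty,\quad K\ge0. \tag{1}$$
The existence theory for such degenerate equations produces $C^{1,1}$ solutions [GTW]. The basic regularity question is when these are smooth.

**Theorem 1.** *Let $n\ge2$, let $\Omega\subset\mathbb R^n$ be open and convex, and let $u\in C^{1,1}_{\rm loc}(\Omega)$ be strictly convex. Suppose $u$ solves (1) a.e., where $K$ is smooth and nonnegative on an open set containing all points $(x,u(x),Du(x))$. If the second smallest eigenvalue of $D^2u$ is locally bounded below a.e. by a positive constant, then $u\in C^\infty(\Omega)$.*

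Strict convexity means that the graph contains no segment. It is automatic if the zero set of $K(x,u,Du)$ contains no segment. The theorem covers hypersurfaces whose Gauss curvature is a smooth nonnegative function of position and normal. It also shows that a strictly convex $C^2$ solution is smooth outside $\{\operatorname{rank}D^2u\le n-2\}$.

Both geometric hypotheses are needed.

- The strictly convex function $(x_1^2+x_2^2)^{3/2}+\frac12\sum_{i\ge3}x_i^2$ has determinant $18(x_1^2+x_2^2)$ and $n-2$ eigenvalues equal to $1$. It is not $C^3$.
- The function $\sum_{i\ge2}x_i^2+(x_2)_+^2$ has determinant $0$ and $n-1$ eigenvalues at least $2$. It is not $C^2$.

**Theorem 2.** *Let $X$ be a $C^{1,1}$ isometric embedding into $\mathbb R^3$ of a smooth Riemannian surface of nonnegative curvature. Suppose that the image is locally the graph of a strictly convex function, and that its mean curvature is locally bounded below a.e. by a positive constant. Then $X$ is $C^\infty$.*

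For a convex embedding, strict convexity is automatic if the curvature vanishes on no geodesic segment.

### Previous results

For $n\ge3$, Rios, Sawyer and Wheeden obtained the conclusion of Theorem 1 in two cases:

- for $C^{2,1}$ solutions of certain subelliptic equations [RSW1];
- for $C^2$ solutions when $K\approx|x|^{2m}$ is a sum of squares of smooth functions, with a further condition if $m\ge2$ [RSW2].

In [RSW3] they describe degeneracy of infinite order as "a challenging open problem in dimensions bigger than two."

For $n=2$, Guan [G] and Guan–Sawyer [GS] proved the theorem under subellipticity assumptions. Daskalopoulos and Savin [DS] described the solutions for $K=|x|^\alpha$. For vanishing of infinite order, smoothness results required $|\partial_2K|\le CK^{3/2}$ [SW], later weakened to $|\partial_2K|\le CK$ [RSW3]. Korobenko, Rios, Sawyer and Shen [KRSS] pass from $C^{1,1}$ to $C^2$ for a particular family of flat functions $K(x_1)$. These last three results assume no lower bound on the Hessian, so they are not special cases of ours.

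Smooth metrics of nonnegative curvature on $S^2$ have $C^{1,1}$ isometric embeddings [GL, HZ], but need not have $C^3$ ones [I]. Li and Su [LS] obtain $C^{2,1}$ embeddings when the zeros of the curvature are nondegenerate. Guan and Li [GL] asked for conditions that give smoothness. Theorem 2 provides an extrinsic one.

**What is new.** Theorem 1 has no condition on the order of vanishing or the structure of $K$. This is new even in the plane. For $n\ge3$, starting from $C^{1,1}$ improves [RSW1, RSW2] even when $K=|x|^2$.

### Method

As in [G, RSW1], we use a partial Legendre transform. The main difficulty is to replace the Evans–Krylov theorem when there is no doubling property or Harnack inequality.

Section 3 finds one scale at which the solution is nearly quadratic in the nondegenerate variables. It uses an entropy functional of the slices, related to the logarithmic estimates of Nash and Moser. Section 4 shows that this flatness persists at all smaller scales, in the spirit of [S]. Section 5 deduces smoothness from Meyer's paralinearization [M] and Fediĭ's device of a Poincaré inequality on a short interval [F].

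## 2. Reduction

Put $k(x)=K(x,u,Du)$ and $\sigma=\sqrt k$. *Glaeser's inequality* says that a nonnegative $C^{1,1}$ function $\phi$ satisfies $|D\phi|\le C\sqrt\phi$ on compact subsets. Hence $\sigma$ is locally Lipschitz.

We use Caffarelli's theorem [C]. If a convex function vanishes on the boundary of a convex set lying between $B_1$ and $B_n$, and its Hessian determinant is $C^\alpha$ and lies between positive constants, then it has interior $C^{2,\alpha}$ bounds. With Schauder theory, this shows that $u$ is smooth on $\{k>0\}$. So we work near a point $x_0$ with $k(x_0)=0$. Write $x=(x_1,x')$.

**Lemma 3.** *After a rotation, $D^2_{x'}u\ge cI$ a.e. near $x_0$.*

For the plane, compare [GS].

*Proof.* Let $H_\rho$ be the mollification of $D^2u$ at scale $\rho$. The $(n-1)$st root of the $(n-1)$st elementary symmetric function is concave on nonnegative matrices. Therefore the second smallest eigenvalue of $H_\rho$ is at least $c$.

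Fix $x$ near $x_0$, and put $\kappa=k(x)$ and $\delta=\kappa^{1/(2n)}+\rho^{1/(n+1)}$. We claim that the convex hull $T$ of $Du(B_\rho(x))$ has width at most $C\delta\rho$.

Normalize so that $x=0$, $u(0)=0$ and $Du(0)=0$. Every $p\in T$ satisfies $u(z)\ge p\cdot z-C\rho^2$ for all $z$. Suppose $B_{2a\rho}(p_0)\subset T$ with $a\ge\delta$. For $p\in B_{a\rho}(p_0)$ we get $u(z)-p\cdot z\ge a\rho|z|-C\rho^2$, so $p\in Du(B_{C\rho/a})$. Comparing volumes gives $a^{2n}\le C(\kappa+\rho^2/a^2)$, and so $a\le C\delta$. The claim follows from John's lemma.

Thus some unit vector $\xi$ satisfies $|H_\rho(x)\xi|+|H_{\rho/2}(x)\xi|\le C\delta$. The lowest eigenlines of these two matrices therefore make an angle at most $C\delta$.

If $\kappa=0$ and $x$ is a Lebesgue point of $D^2u$, sum these angles over all dyadic $\rho\le\rho_0$.

If $\kappa>0$, sum only down to $\rho\approx\kappa^2$. On $B_{c\sqrt\kappa}(x)$ we have $k\approx\kappa$ and $D^2u\ge c\kappa I$. The section of $u$ at $x$ of height $c'\kappa^2$ lies in this ball and contains $B_{c''\kappa}(x)$. Normalizing this section and applying Caffarelli's theorem gives $[D^2u]_{C^{1/2}}\le C\kappa^{-1/2}$ on a ball of radius comparable to $\kappa$. Hence $|H_\rho(x)-D^2u(x)|\le C\kappa^{1/2}$ at the last scale.

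In both cases the lowest eigenlines of $D^2u(x)$ and $H_{\rho_0}(x)$ make an angle at most $C(\rho_0^{1/(n+1)}+\kappa^{1/(4n)})$. Fix $\rho_0$ small and use the continuity of $H_{\rho_0}$. ∎

### The transformed equation

Let $d=n-1$. The map $x\mapsto(t,y)=(x_1,D_{x'}u)$ is locally bi-Lipschitz. Put $v(t,y)=x'\cdot y-u$. From now on $\nabla$ and $\operatorname{div}$ act in $y$. Set
$$w=\nabla v=x',\qquad Q=\nabla^2v=(D^2_{x'}u)^{-1},\qquad U=\operatorname{cof}Q,\qquad V=(v,v_t,w).$$
We have $v_t=-u_{x_1}$. On a small box $\mathcal B$, the function $v$ is $C^{1,1}$ and
$$v_{tt}+k\det Q=0,\qquad \Lambda^{-1}I\le Q\le\Lambda I,\qquad k=F(t,y,V), \tag{2}$$
where $F$ is smooth and nonnegative. The matrix $U$ is divergence free and $UQ=(\det Q)I$. In particular,
$$w_{tt}+\operatorname{div}(kU\nabla w)=0. \tag{3}$$
It suffices to prove that $v\in C^\infty(\mathcal B)$. An expression such as $\sigma\nabla Q$ is computed on $\{k>0\}$ and set equal to zero elsewhere.

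**Lemma 4.** *We have $w_t\in H^1_{\rm loc}$ and $\sigma\nabla Q\in L^2_{\rm loc}$.*

*Proof.* Work in the $x$ variables. Let $A=D^2u(x)$ and $B=D^2u(x+z)$, with $x'$-blocks $A',B'$ and determinants $k_A,k_B$. Let $a,b$ be the values of $w_t=-(D^2_{x'}u)^{-1}D_{x'}u_{x_1}$ at the two points. Put $N=A'^{-1}B'$. The Schur complement formula gives
$$\operatorname{cof}A:B=\det A'\,\langle B'(a-b),a-b\rangle+\frac{k_B}{\det N}+k_A\operatorname{tr}N.$$
The eigenvalues of $N$, together with $1/\det N$, have product $1$ and lie in a compact subset of $(0,\infty)$. Hence
$$\operatorname{tr}N+1/\det N-n\ge c|A'-B'|^2.$$
Also $|k_B-k_A|\le C(|z|\sqrt{k_A}+|z|^2)$. It follows that
$$\operatorname{cof}A:(B-A)\ge k_B-k_A+c|a-b|^2+ck_A|A'-B'|^2-C|z|^2.$$
Add the inequalities for $z$ and $-z$, and integrate against a nonnegative cutoff. Since $\operatorname{cof}D^2u$ is divergence free, two integrations by parts show that the left side is $O(|z|^2)$. So is the integral of the second difference of $k$. Divide by $|z|^2$, let $z\to0$, and change variables. ∎

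Let $\mathcal H$ be the class of bounded functions $\varphi$ with $\varphi_t,\ \sigma\nabla\varphi\in L^2_{\rm loc}$. It contains $Q$ and is closed under products and smooth compositions. Letting $\epsilon\to0$ in $(\sigma-\epsilon)_+\varphi$ shows that $\nabla(\sigma\varphi)=\sigma\nabla\varphi+\varphi\nabla\sigma$ in distributions. By Friedrichs' commutator lemma, the mollifications of $\varphi$ satisfy $\sigma\nabla\varphi^\epsilon\to\sigma\nabla\varphi$ in $L^2_{\rm loc}$.

**Lemma 5.** *Let $f=\operatorname{tr}Q^{-1}$. For every compactly supported $\varphi\in\mathcal H$ with $\varphi\ge0$,*
$$-\iint(f_t\varphi_t+kU\nabla f\cdot\nabla\varphi)\ge\iint(ck|\nabla Q|^2-C)\varphi. \tag{4}$$

*Proof.* Put $\mathcal L=\partial_t^2+\operatorname{div}(kU\nabla)$ and $W=Q^{-1}$. On $\{k>0\}$, Glaeser's inequality for $F$ gives $|\nabla^2k|\le C(1+\sigma|\nabla Q|+|Q_t|)$. Differentiating (2) twice there, we obtain
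$$\mathcal LQ_{lm}=k\det Q\,\big[\operatorname{tr}(W\partial_lQ\,W\partial_mQ)-\operatorname{tr}(W\partial_lQ)\operatorname{tr}(W\partial_mQ)\big]+O(1+\sigma|\nabla Q|+|Q_t|).$$
The right side is locally integrable.

As a distribution on $\mathcal B$, $\mathcal LQ_{lm}=\operatorname{div}Y$ with $|Y|\le C\sigma(1+\sigma|\nabla Q|)$. Take a cutoff $\eta(\sigma/\epsilon)$ that vanishes for $\sigma\le\epsilon$ and equals $1$ for $\sigma\ge2\epsilon$. Then $Y\cdot\nabla[\eta(\sigma/\epsilon)]\to0$ in $L^1_{\rm loc}$. So the formula holds on all of $\mathcal B$, with right side zero on $\{k=0\}$. By mollification we may test it with $\varphi\,\partial f/\partial Q_{lm}=-\varphi(W^2)_{lm}$.

At a given point, diagonalize $Q=\operatorname{diag}(q_a)$. The bracket contributes at least $-k(\det Q)\,T$, where
$$T=\sum_{a,b,c}\frac{v_{abc}^2}{q_a^2q_bq_c}\ge c|\nabla Q|^2.$$
The second derivatives of $f$ with respect to $Q$ contribute $2k(\det Q)\,T+2\operatorname{tr}(WQ_tWQ_tW)$. The error term is absorbed, and (4) follows. ∎

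### Intervals around a base point

For a base point $(t_0,y_0)\in\mathcal B$, define
$$\kappa(t)=k(t,y_0),\qquad m_h=\kappa/h^2,$$
$$g(t)=v(t_0,y_0)+v_t(t_0,y_0)(t-t_0)-v(t,y_0),\qquad I(H)=\{g\le H^2\}.$$
By (2) and continuity, for every $y_0$,
$$\Lambda^{-d}\kappa\le g''\le\Lambda^d\kappa. \tag{5}$$
The function $\kappa$ *vanishes on no interval*. Otherwise $Du=(-v_t,y_0)$ would be constant along a curve, contradicting strict convexity. So, for small $H$, the sets $I(H)$ are compact intervals shrinking to $t_0$.

Since $\sigma$ is Lipschitz,
$$|k-\kappa|+h|\nabla k|\le Ch^2(\sqrt{m_h}+1)\quad\text{for } y\in B_h(y_0). \tag{6}$$

**Lemma 6.** *For each base point there is $c_*>0$ with the following property. For every $b>1$ there are arbitrarily small $H$, and points $t_*\in I(H/b)$, such that*
$$\operatorname{dist}(t_*,\partial I(H'))\ge c_*|I(H')|\quad\text{for all } H'\in[H/b,H].$$

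*Proof.* Suppose that for every $b$ we have $|I(H/b)|\ge|I(H)|/2$ for arbitrarily small $H$. Then take $t_*$ to be the midpoint of $I(H/b)$, and $c_*=1/4$.

Otherwise $|I(H)|\le CH^\gamma$ for some $\gamma>0$. We show that $t_*=t_0$ then works for all small $H$.

On $I(H)$, the curve $V(t,y_0)$ is within $CH$ of an affine function of $t$ with bounded slope. For $v$ and $v_t$ this follows from $g\le H^2$ and $|g'|\le C\sqrt g$. For $w$, let $D(t,y)$ be $v(t,y)$ minus its linear interpolation in $t$ between the endpoints of $I(H)$. Then $D\ge0$ by concavity, $D(t,y_0)\le H^2$, and $|\nabla^2D|\le C$. Glaeser's inequality gives $|\nabla D(t,y_0)|\le CH$, as required.

Now expand $F$ along this affine curve by Taylor's formula, to a fixed order greater than $2/\gamma$. Since $\sqrt F$ is Lipschitz, we obtain a polynomial $P$ of fixed degree with $\kappa+H^2\approx P$ on $I(H)$.

Write $I(H)=[t_0-\ell_-,t_0+\ell_+]$, where, say, $\ell_-\le\ell_+$. By (5) and the equivalence of norms on polynomials,
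$$\ell_+^2\max P\le C\int_{t_0}^{t_0+\ell_+}(t_0+\ell_+-t)P\,dt\le CH^2=Cg(t_0-\ell_-)\le C\ell_-^2\max P.$$
Thus $\ell_-\ge c\ell_+$. ∎

## 3. Finding a flat scale

Let $p=2d$. Define the excess
$$e(t,y,h)=\frac1h\inf_{\ell\text{ affine}}\Big(\frac1{|B_h|}\int_{B_h(y)}|w(t,\cdot)-\ell|^p\Big)^{1/p}.$$
It is bounded, continuous in $(t,y)$, and satisfies
$$e(t,y,\theta h)\le\theta^{-3/2}e(t,y,h)\qquad(0<\theta\le1). \tag{7}$$

Fix a base point, say with $y_0=0$, and a small radius $\rho$. Let $o_h(t)$ be the $L^1$ mean oscillation of $Q(t,\cdot)$ on $B_h$. It is continuous in $t$ by Lemma 4. Put
$$\mathcal V_h=\sum_{i\ge0}(4/9)^i\,o_{(3/2)^ih},$$
where only radii at most $\rho$ are included.

**Lemma 7.** *There is $C_0$ such that, for every $A>0$, there are a constant $C_A\ge1$ and continuous functions $\Psi_h(t)\in[0,C_A]$ satisfying*
$$\Psi_h''\ge m_h\big(\Psi_h-\Psi_{3h/2}+A\mathcal V_h-C_0\big)-C_A \tag{8}$$
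*for all small $h$, in distributions on a fixed interval about $t_0$.*

*Proof.* Fix $\chi\in C_c^\infty(B_\rho)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{\rho/2}$. Let $\gamma=\gamma_h$ be the probability density proportional to $\chi^2e^{-|y|/h}$. For a large parameter $\lambda$, define
$$\Psi_h(t)=\max\Big\{\int\big(\lambda fP-(P-1)\log P\big)\gamma\,dy:\ P>0,\ \int P\gamma=1\Big\}.$$
Then $0\le\Psi_h\le C\lambda$. By concavity, the maximizer is given by
$$\log P+1-1/P=\lambda f-M(t),$$
where $M(t)$ is fixed by the constraint. The number $M(t)$ lies between the essential bounds of $\lambda f$. So $q=\log P$ satisfies $|q|\le C\lambda$. The constraint also gives $|M(t)-M(t')|\le C_\lambda\|f(t)-f(t')\|_{L^1(\gamma)}$. Hence $M\in H^1$, $P\in\mathcal H$, and $\Psi_h'=\lambda\int f_tP\gamma$.

In Steps 1 and 2, constants without a subscript do not depend on $\lambda$ or on the radius $R$ introduced below.

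*Step 1: the second derivative.* Since $\int P_t\gamma=0$,
$$\lambda\int f_tP_t\gamma=\int(P^{-1}+P^{-2})P_t^2\gamma\ge0.$$
Also $\lambda P\nabla f=(1+P)\nabla q$. Testing (4) with $\lambda\xi(t)P\gamma$, where $\xi\ge0$, gives
$$\Psi_h''\ge c\int k\big[(1+P)|\nabla q|^2+\lambda P|\nabla Q|^2\big]\gamma-C\int k(1+P)\frac{|\nabla\gamma|^2}{\gamma}-C\lambda.$$
The second integral is at most $Cm_h+C_\lambda$. Indeed, $k\le2\kappa+C|y|^2$ and $\int(1+P)\gamma=2$, while the term containing $\nabla\chi$ is exponentially small in $1/h$.

Let $R$ be large. There is a threshold $m_R$ such that $m_h(t)\ge m_R$ implies $k\ge\kappa/4$ on $B_{Rh}$. Where $m_h<m_R$, the bound just proved gives (8) after enlarging $C_A$. For the remaining $t$,
$$\Psi_h''\ge m_h(c\mathcal D-C)-C_\lambda,\qquad \mathcal D=h^2\int_{B_{Rh}}\big[(1+P)|\nabla q|^2+\lambda P|\nabla Q|^2\big]\gamma.$$

*Step 2: changing scale.* Put $\tilde\gamma=\gamma_{3h/2}$ and $\mathcal M=h^{-1}\int|y|P\gamma$. Using $P\gamma/\tilde\gamma$ as a competitor for $\Psi_{3h/2}$, we get
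$$\Psi_h-\Psi_{3h/2}\le\int q(\gamma-\tilde\gamma)+\int(P\gamma-\tilde\gamma)\log\frac\gamma{\tilde\gamma}\le\int q(\gamma-\tilde\gamma)-\frac{\mathcal M}3+C.$$
Since $\int\tilde\gamma^2/\gamma\le C$, the last integral is at most $C\inf_{a\in\mathbb R}\|q-a\|_{L^2(\gamma)}$.

The Poincaré constant of a log-concave probability measure is bounded by a constant times its second moment [B]. So the measures $e^{-|y|}1_{B_R}dy$ satisfy a Poincaré inequality uniformly in $R\ge1$. Take $R$ so large, depending on $\lambda$, that the region $|y|>Rh$ contributes at most $1$ to the norm. The integral is then at most $C(\sqrt{\mathcal D}+1)$. Combining this with Step 1,
$$\Psi_h''\ge m_h\big(\Psi_h-\Psi_{3h/2}+c(\mathcal D+\mathcal M)-C\big)-C_\lambda.$$

*Step 3: the gain.* It remains to show that $c(\mathcal D+\mathcal M)\ge A\mathcal V_h-1$ when $\lambda$ is large. Since $\mathcal V_h$ is bounded, we may assume $\mathcal D+\mathcal M\le A'$, where $A'$ depends only on $A$. Rescale to $h=1$ and fix $L\ge2A'$; we will have $R\ge L$. In this step $C'$ depends only on $A'$ and $L$.

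At least half the mass of $P\gamma$ lies in $B_L$, and $\|\sqrt P\|_{H^1(B_L)}\le C'$. By the Sobolev inequality, $P\ge1/4$ on a subset of $B_L$ of measure at least $1/C'$. The Poincaré inequality then gives $\|q_-\|_{L^2(B_L)}\le C'$.

Let $T=\frac14\log\lambda$. Let $\phi(q)$ equal $1$ for $q\ge-T$, equal $0$ for $q\le-2T$, and be linear in between. In $L^2(B_L)$,
$$\|1-\phi(q)\|\le C'/T,\qquad\|\nabla(\phi(q)Q)\|\le C'(e^T\lambda^{-1/2}+1/T).$$
So $Q$ is within $C'/\log\lambda$ of a constant in $L^2(B_L)$. Hence $\mathcal V_h\le CL^{-2}+C'/\log\lambda$. Choose $L$ and then $\lambda$ to make this at most $1/A$, and choose $R$ last. ∎

**Proposition 8.** *For each base point and all $\varepsilon,L>0$, there are arbitrarily small $h$ such that $e(t,y_0,h)\le\varepsilon$ for every $t\in I(Lh)$.*

*Proof.* Take $A$ large and fix an integer $N\ge C_A+1$. Put $h_j=(2/3)^jh$ for $0\le j\le N$, and write $m_j,o_j$ for $m_{h_j},o_{h_j}$. Choose $h$ small and $t_*$ by Lemma 6, with $H=Lh$ and $b=(3/2)^N$.

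Let $J=I(\sqrt h)$ and $\beta=g/h$. Then $|J|\to0$ as $h\to0$, and
$$\beta=1\text{ on }\partial J,\qquad\beta\le L^2h\text{ on }I(Lh),\qquad\beta''\le\Lambda^dh\,m_j.$$
Let $E_j$ solve $E_j''=m_j(E_j-o_j)$ on $J$ with zero boundary values. Then $0\le E_j\le C$.

*Step 1: some $E_j(t_*)$ is small.* Put $\Theta_j=\Psi_{h_j}+A\sum_{i=1}^jE_i$. Since $m_i=(4/9)^{j-i}m_j$, (8) gives
$$\Theta_j''\ge m_j(\Theta_j-\Theta_{j-1}-C_0)-C_A.$$
Let $C'$ be an upper bound for all the $\Theta_j$, independent of $h$. Maximize
$$\Theta_j(t)-(C_0+1)j-C'\beta(t)+C_A(t-t_0)^2$$
over $0\le j\le N$ and $t\in J$.

Near an interior maximum with $j\ge1$ we would have $\Theta_j-\Theta_{j-1}\ge C_0+\frac12$. For small $h$ the displayed function would then be strictly convex there, which is impossible. So the maximum occurs at $j=0$ or on $\partial J$. For small $h$ this gives $\Theta_N(t_*)\le(C_0+2)N$. Hence some $j$ satisfies
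$$E_j(t_*)\le(C_0+2)/A.$$

*Step 2: $E=E_j$ is small on $I=I(Lh_j)$.* By (5),
$$\int_I\operatorname{dist}(t,\partial I)\,m_j\,dt\le2\Lambda^dL^2.$$
Taylor's formula, $E''\le m_jE$ and the choice of $t_*$ give, for $t\in I$,
$$E(t)\le E(t_*)+E'(t_*)(t-t_*)+c_*^{-1}\Big|\int_{t_*}^t\operatorname{dist}(\tau,\partial I)\,m_jE\,d\tau\Big|.$$
Suppose $E'(t_*)\ge0$; the other case is symmetric. Gronwall's inequality gives $E\le C_LE(t_*)$ to the left of $t_*$. Since $E\ge0$ at the left endpoint, it follows that $E'(t_*)|I|\le C_LE(t_*)$. Gronwall's inequality now applies to the right as well. Thus $E\le C_L/A$ on $I$.

*Step 3: the excess.* Let $\mathcal N(t)$ be $h_j^{-2}$ times the distance from $v(t,\cdot)$ to the quadratic polynomials, in the averaged $L^1(B_{h_j})$ norm. Poincaré's inequality gives $\mathcal N\le Co_j$. As $\mathcal N$ is a seminorm of $v(t,\cdot)$, (2) and (6) give $\mathcal N''\ge-Cm_jo_j-C(\sqrt{m_j}+1)$. So, for a fixed constant $C_2$, the function $z=\mathcal N-C_2E$ satisfies
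$$z''\ge m_jz-C(\sqrt{m_j}+1).$$
Given $\tau>0$, take $C_\tau$ large and $h$ small. Then $z-(\sup\mathcal N)\beta+C_\tau(t-t_0)^2$ is strictly convex on $\{z>\tau\}$. As in Step 1, $z\le2\tau$ on $I(Lh)$ for small $h$.

Therefore $\mathcal N\le2\tau+C_L/A$ on $I(Lh_j)$. By the bound on $Q$ and the Arzelà–Ascoli theorem, $e(t,y_0,h_j)$ is small when $\mathcal N(t)$ is small. Choosing $\tau$ small and $A$ large finishes the proof. ∎

## 4. Flatness persists

**Lemma 9.** *There are $\theta,\varepsilon_1\in(0,1)$ and $C_1\ge\sup e$, and for each $\eta>0$ there is $r_\eta>0$, with the following property. Fix $y_0,h$, and write $e(t)=e(t,y_0,h)$ and $m=m_h$. Let $J$ be a compact interval with $|J|\le r_\eta$ on which $e\le\varepsilon_1$. Suppose $b\in C^{1,1}(J)$ satisfies*
$$b''\le mb,\qquad b\ge\eta+e/4,\qquad b\ge C_1\text{ on }\partial J.$$
*Then $e(t,y_0,\theta h)\le2b(t)$ on $J$.*

*Proof.* Translate $y_0$ to $0$. Divide $y$ and $w$ by $h$, and $k$ by $h^2$, leaving $t$ unchanged. Equation (3) is preserved. On $B_1$ we have $|k-m|+|\nabla k|\le C\nu$, where $\nu=\sqrt m+1$. Lemma 4 justifies the differentiations in $t$ below.

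*Step 1: an energy bound.* Take $\zeta\in C_c^\infty(B_1)$ equal to $1$ on $B_{3/4}$. Let $\ell(t)$ be the projection of $w(t,\cdot)$ onto the affine maps in $L^2(\zeta^2)$. Put
$$\bar Q=\nabla\ell,\qquad Z=\int|w-\ell|^2\zeta^2,\qquad D=\int_{B_{3/4}}|Q-\bar Q|^2.$$
Then $Z\le Ce^2$. Testing (3) with $(w-\ell)\zeta^2$ and using $\operatorname{div}U=0$ gives
$$Z''\ge cmD-Cme^2-C\nu. \tag{9}$$

*Step 2: high frequencies.* Fix a large integer $M=M(d)$. Let $S$ be convolution, at a small scale $\delta$, with a fixed kernel in $C_c^\infty(B_1)$ having integral $1$ and vanishing moments of orders $1,\dots,M$. Put
$$R=w-Sw,\qquad\gamma=(\tfrac14-|y|^2)_+^M,\qquad\mathcal N=\|R\|_{L^p(\gamma)},\qquad\mathcal E=\int|R|^{p-2}|\nabla R|^2\gamma.$$
On $B_{1/2}$ we have $|\nabla^2Sw|\le C\delta^{-5/2}e$. Taking $\theta=\delta^3$ with $\delta$ small, we obtain
$$e(t,y_0,\theta h)\le\delta^{-5}\mathcal N+e/4. \tag{10}$$

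We claim that
$$\int|R|^p\Big(\gamma+\frac{|\nabla\gamma|^2}\gamma\Big)\le C\delta^{1/2}\mathcal E+C(\delta^6e)^p. \tag{11}$$
The region $\frac14-|y|^2\le\delta^{1/4}$ contributes at most $C\delta^{(M-2)/4}e^p$. Cover the rest by balls $B$ of radius $\delta^{1/2}$ with bounded overlap. On each ball, $\gamma$ is comparable to a constant and $|\nabla\gamma|^2/\gamma\le C\delta^{-1/2}\gamma$.

By the moment conditions, the average $R_B$ of $R$ against a smooth bump on $B$ is $O(\delta^{(M-d)/2}e)$. The Poincaré inequality for $|R|^{p/2-1}R$ gives
$$\int_B|R-R_B|^p\le C\delta\int_B|R|^{p-2}|\nabla R|^2.$$
Summing over the balls proves (11).

*Step 3: the equation for $R$.* We have
$$R_{tt}+\operatorname{div}(kU\nabla R)=m\big(\nabla S\det Q-U:\nabla^2Sw\big)+O_\delta(\nu).$$
Expanding the determinant at $\bar Q$ gives $\nabla S\det Q=\operatorname{cof}\bar Q:\nabla^2Sw+O_\delta(D)$. Moreover $|Q-\bar Q|\le|\nabla R|+C_\delta e$. So the right side is
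$$O_\delta\big(me|\nabla R|+me^2+mD+\nu\big).$$
By convexity of the norm, $\mathcal N''\ge\mathcal N^{1-p}\int|R|^{p-2}R\cdot R_{tt}\,\gamma$. Integrating by parts, we find that where $\mathcal N\ge\delta^5\eta$,
$$\mathcal N''\ge m\mathcal N^{1-p}\Big[c\mathcal E-\int|R|^p\Big(C\frac{|\nabla\gamma|^2}\gamma+C_\delta e^2\gamma\Big)\Big]-C_\delta m(e^2+D)-C_{\delta,\eta}\nu. \tag{12}$$

*Step 4: comparison.* Let $z=\delta^{-5}\mathcal N+A_\delta Z$, with $A_\delta$ so large that (9) cancels the term containing $D$ in (12). Choose $C_1$ larger than the uniform bounds for $z$ and $e$. If $\varepsilon_1$ is small depending on $\delta$, then $A_\delta Z\le e/8$. On the open set $\{z>b\}$ we therefore have
$$\delta^{-5}\mathcal N\ge\eta+e/8,\qquad z\le2\delta^{-5}\mathcal N.$$
On this set the last term of (11) can be absorbed. Fix $\delta$ small, and then $\varepsilon_1$. The bracket in (12) is then at least $4\mathcal N^p$, and
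$$z''\ge3m\delta^{-5}\mathcal N-C_\eta\nu\ge m(z+\eta)-C_\eta\nu\ge mz-C'_\eta.$$
Thus $(z-b)''\ge-C'_\eta$ on $\{z>b\}$, while $z<b$ on $\partial J$. If $r_\eta$ is small, then $z\le b+C'_\eta|J|^2\le b+\eta$. Now apply (10). ∎

**Proposition 10.** *As $h\to0$, $e(t,y,h)\to0$ locally uniformly in $\mathcal B$.*

*Proof.* Fix an integer $l$ with $2C_1\theta^{l/2}\le\varepsilon_1/2$. Let $0<\eta<C_1/2$ satisfy $4\eta\theta^{-3l/2}\le\varepsilon_1/2$. For a base point, put
$$e_j(t)=e(t,y_0,\theta^jh),\qquad b_j=\eta\Big(2+\frac{g}{\Lambda^d(\theta^jh)^2}\Big),\qquad J_j=\{b_j\le C_1\}.$$
By Proposition 8 we can choose $h$ so that
$$|J_0|<r_\eta,\qquad e_0<\eta\theta^{3l/2}\text{ on }J_0.$$
By continuity and the strict convexity of $g$, these two conditions hold with the same $h$ for all nearby base points.

We claim that $e_j\le2b_j$ on $J_0$ for all $j$. For $j\le l$ this follows from (7). Suppose it holds up to some $j\ge l$. On $J_j$,
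$$e_j\le\theta^{-3l/2}e_{j-l}\le2\theta^{-3l/2}(2\eta+\theta^{2l}C_1)\le\varepsilon_1.$$
Also $b_j\ge\eta+e_j/4$, and $b_j''\le m_{\theta^jh}b_j$ by (5). Lemma 9 gives $e_{j+1}\le2b_j\le2b_{j+1}$ on $J_j$. Outside $J_j$ the bound holds because $e\le C_1$. This proves the claim.

In particular $e_j(t_0)\le4\eta$ for all $j$. By (7), the excess is at most $4\theta^{-3/2}\eta$ at all scales below $h$, throughout a neighborhood of the original base point. Since $\eta$ is arbitrarily small, the proposition follows. ∎

## 5. Proof of Theorem 1

Fix a point of $\mathcal B$, taken as the origin, and a large integer $s$.

**Localization.** Multiply $v$ by a cutoff in $y$ equal to $1$ on a ball $B_{2\rho}$. Multiply $F$ by the square of a compactly supported cutoff that vanishes for $|y|\ge2\rho$ and equals $1$ near the graph of $V$ over $|y|\le\rho$. We keep the notation $v,V,Q,F$, and put $\sigma^2=F(t,y,V)$ and $G=\sigma^2\det Q$. For small $t$, these functions are now defined for all $y\in\mathbb R^d$. The function $v_{tt}+G$ is bounded, has compact support in $y$, and vanishes for $|y|<\rho$.

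Let $S_j$ be the usual Littlewood–Paley operators in $y$, with symbol $1$ on $|\xi|\le2^j$ and supported in $|\xi|<2^{j+1}$. Put $\Delta_j=S_j-S_{j-1}$. Write $v_j=\Delta_jv$, and similarly $V_j$ and $Q_j$.

Let $r>0$ be small. Choose $-r<t_-<0<t_+<r$ with $k(t_\pm,0)>0$. Choose $\chi\in C_c^\infty(B_{\rho/2})$ such that
$$\chi\ge0,\qquad\chi(0)>0,\qquad|\nabla\chi|\le r,\qquad k>0\text{ on }\{t_\pm\}\times\operatorname{supp}\chi.$$
The function $v$ is smooth near this last set. So $v_j(t_\pm,\cdot)$ decays on $\operatorname{supp}\chi$ faster than every power of $2^{-j}$.

Let $\|\cdot\|$ denote the norm of $L^2([t_-,t_+]\times\mathbb R^d)$. For a truncation parameter $j_1$, define
$$\omega_j=(1+2^{\min(j,j_1)}\chi)^s,\qquad\sigma_j=\sigma+2^{-j},\qquad\beta_j=r\sigma_j+2^{-j}.$$
Below, $j_0$ is an integer that is large depending on $r$. Constants in $\lesssim$ are independent of $r,\chi,j_0,j_1$ and of the frequency indices. Constants $C'$ may depend on $r,\chi,j_0$, but not on $j_1$ or the frequency indices.

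Each of these weights changes by a factor $\lesssim(1+2^j|y-y'|)^s$ between $y$ and $y'$. Hence convolution with a rapidly decreasing kernel at scale $2^{-j}$ is uniformly bounded in the weighted norms used below, and Bernstein's inequalities hold in them. Also
$$\omega_j\le2^{s(j-i)_+}\omega_i,\qquad\sigma_i\le2^{(j-i)_+}\sigma_j,\qquad|\nabla\omega_j|\lesssim r2^j\omega_j.$$
Put
$$\mathcal X=\sup_{j\ge1}\big(2^j\|\omega_j\sigma_jQ_j\|+4^j\|\omega_j\partial_tv_j\|\big),\qquad\mathcal Y=r\mathcal X+C'.$$
By Lemma 4, $\nabla(\sigma Q)$ and $Q_t$ belong to $L^2$. Moreover $\|[\Delta_j,\sigma]Q\|\lesssim2^{-j}$. So the supremum is finite when $\omega_j$ is replaced by $1$. Therefore $\mathcal X<\infty$ for each $j_1$. We shall bound it independently of $j_1$.

Apply the Poincaré inequality in $t$ to $(\omega_j-1)v_j$. Together with $\|v_j\|\lesssim4^{-j}$, this gives $4^j\|\omega_jv_j\|\lesssim\mathcal Y$. If $2^{-j_0}\le r$, it follows that
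$$\|\omega_j\beta_jQ_j\|+\|\omega_jV_j\|\lesssim2^{-j}\mathcal Y\qquad(j\ge j_0). \tag{13}$$

**Paralinearization.** Telescoping $F(t,y,S_iV)\det S_iQ$, we write
$$G=G_0+\sum_{i>j_0}(A_i:Q_i+\Gamma_i\cdot V_i).$$
Here $G_0$ is smooth and compactly supported in $y$, uniformly in $t$, and
$$A_i=\int_0^1F(t,y,V^\tau)\operatorname{cof}Q^\tau\,d\tau,\qquad\Gamma_i=\int_0^1F_V(t,y,V^\tau)\det Q^\tau\,d\tau,$$
with $V^\tau=S_{i-1}V+\tau V_i$ and $Q^\tau=S_{i-1}Q+\tau Q_i$.

Let $a_j$ be the cofactor matrix of the mollification of $Q$ at scale $2^{-j}$ by a nonnegative compactly supported kernel. It is uniformly positive on $\operatorname{supp}\chi$ for $j\ge j_0$.

By Proposition 10, the rescaled functions $Q(t,y+h\,\cdot)$ approach constants weak-$*$ in $L^\infty$, uniformly in $(t,y)$. So for every Schwartz function $\phi$ of integral zero, $h^{-d}\phi(\cdot/h)*Q\to0$ uniformly. Taking $j_0$ large, we obtain, for $1\le|\alpha|\le s+3$ and $|i-j|\le3$,
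$$2^{-i|\alpha|}|\nabla^\alpha\operatorname{cof}Q^\tau|+|\operatorname{cof}Q^\tau-a_j|+2^{-j}|\nabla a_j|\le r. \tag{14}$$

Since $V$ is Lipschitz, $|V^\tau-V|\lesssim2^{-i}$, and $|\nabla^\alpha V^\tau|\lesssim2^{i(|\alpha|-1)}$ for $\alpha\ne0$. By Glaeser's inequality, $F\lesssim\sigma_i^2$ and $|DF|\lesssim\sigma_i$ at $(t,y,V^\tau)$. Thus, for $|\alpha|\le s+3$,
$$|\nabla^\alpha A_i|\lesssim2^{i|\alpha|}\sigma_i\beta_i\quad(\alpha\ne0),\qquad|\nabla^\alpha\Gamma_i|\lesssim2^{i|\alpha|}\sigma_i,$$
and
$$|A_i-\sigma^2a_j|+2^{-j}|\nabla(\sigma^2a_j)|\lesssim\sigma_j\beta_j\qquad(|i-j|\le3). \tag{15}$$

For $j\ge j_0+4$, put $E_j=\Delta_jG-\sigma^2a_j:Q_j$. We estimate its terms in two ranges.

- Suppose $|i-j|\ge4$, and let $l=\max(i,j)-3$. By the frequency supports, we may replace $A_i$ and $\Gamma_i$ by $(1-S_l)A_i$ and $(1-S_l)\Gamma_i$. Taylor's formula bounds these by $2^{-(s+3)(j-i)_+}$ times $\sigma_i\beta_i$ and $\sigma_i$, respectively.
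- For $|i-j|\le3$, use $Q_j=\sum_{|i-j|\le3}\Delta_jQ_i$. By (15), $\Delta_j(A_i:Q_i)-\sigma^2a_j:\Delta_jQ_i$ is dominated by a rapidly decreasing average of $\sigma_j\beta_j|Q_i|$ at scale $2^{-j}$. The term containing $\Gamma_i$ is estimated directly.

With (13), this gives
$$\|\omega_j\sigma_j^{-1}E_j\|\lesssim\sum_{i>j_0}2^{-2(j-i)_+}\big(\|\omega_i\beta_iQ_i\|+\|\omega_iV_i\|\big)+C'2^{-j}\lesssim2^{-j}\mathcal Y. \tag{16}$$

**The energy estimate.** On $\operatorname{supp}\chi$ we have
$$\partial_t^2v_j+\sigma^2a_j:\nabla^2v_j=-E_j$$
up to a rapidly decaying error. Put $\varrho=\omega_j-1$, multiply by $\varrho^2v_j$, and integrate by parts. The boundary terms decay rapidly, and $|\nabla(\varrho^2\sigma^2a_j)|\lesssim2^j\omega_j^2\sigma_j\beta_j$. Therefore
$$\begin{aligned}\|\varrho\,\partial_tv_j\|^2+\|\varrho\sigma\nabla v_j\|^2&\lesssim2^j\|\omega_j\sigma_j\nabla v_j\|\,\|\omega_j\beta_jv_j\|+\|\omega_j\sigma_j^{-1}E_j\|\,\|\omega_j\sigma_jv_j\|+C'16^{-j}\\&\lesssim16^{-j}(\mathcal X\mathcal Y+C').\end{aligned}$$
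Add the unweighted bounds and (13). The indices $j<j_0+4$ contribute at most $C'$. We obtain $\mathcal X\lesssim\sqrt{\mathcal X\mathcal Y}+\mathcal Y$, and hence
$$\mathcal X\lesssim r\mathcal X+C'.$$
For $r$ small, depending on $s$, this gives $\mathcal X\le C'$. Now let $j_1\to\infty$.

**Conclusion.** The Sobolev inequality in $t$ and the weighted Bernstein inequality give
$$|\nabla^\alpha v_j|\le C_\alpha2^{j(|\alpha|+d/2-2-s)}$$
near the origin. Since $v_{tt}$ is bounded, $|\nabla^\alpha\partial_t^2v_j|\le C_\alpha2^{j|\alpha|}$. Interpolation in $t$ then bounds $|\nabla^\alpha\partial_tv_j|$ by a constant times the geometric mean of these two bounds.

The point and $s$ were arbitrary. So all $y$-derivatives of $v$ and $v_t$ are continuous in $\mathcal B$. Equation (2) now gives all $t$-derivatives by induction. Thus $v$ is smooth, and inverting the Legendre transform shows that $u$ is smooth. ∎

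## 6. Proof of Theorem 2

Write the image locally as the graph of $u$. In smooth coordinates on the surface, define $\phi\in C^{1,1}$ by $X(\phi(x))=(x,u(x))$. Let $\mathcal K$ be the Gauss curvature and $\Gamma^a_{bc}$ the Christoffel symbols. The Gauss equation and the transformation law for the connection give, a.e.,
$$\det D^2u=\mathcal K(\phi)(1+|Du|^2)^2,\qquad\phi^a_{ij}+\Gamma^a_{bc}(\phi)\phi^b_i\phi^c_j=\frac{u_l\,u_{ij}}{1+|Du|^2}\,\phi^a_l. \tag{17}$$
The square root of the determinant is Lipschitz. Where the determinant is positive, $u$ and $\phi$ are smooth by bootstrapping. So Lemmas 3 and 4 apply, and as before $k$ vanishes on no $t$-interval.

Here $d=1$, so all cofactors equal $1$ and (14) is trivial. Sections 3 and 4 are therefore not needed. We repeat Section 5 with the Lipschitz function $\Phi=(\phi,D\phi)$, cut off in $y$, added to the components of $V$. The only new point is to prove (13) for $\Phi$.

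Put $Z=(w,v_t)$. By (17), $d\Phi$ is a linear combination of $dt,dy,dZ$ with coefficients smooth in $(y,V)$. In particular, for $|y|<\rho$,
$$\partial_y\Phi=\Theta_0(y,V)+\Theta_1(y,V)\,\partial_yZ,$$
where we may take $\Theta_0,\Theta_1$ smooth and compactly supported. Telescoping writes the right side as a function smooth in $y$ plus
$$\sum_{i>j_0}\big(\partial_y(A_i'Z_i)+\Gamma_i'V_i\big),\qquad|\partial_y^\alpha A'_i|+|\partial_y^\alpha\Gamma'_i|\lesssim2^{i\alpha}.$$
Apply the multiplier $\partial_y^{-1}\Delta_j$ and argue as for (16). This gives
$$\|\omega_j\Phi_j\|\lesssim\sum_{i>j_0}2^{-2(j-i)_+}\big(\|\omega_iZ_i\|+2^{-j}\|\omega_iV_i\|\big)+C'2^{-j}.$$
The quantity $\mathcal W=\sup_j2^j\|\omega_j\Phi_j\|$ is finite because $\Phi$ is Lipschitz. The last estimate, with (13) for the original components of $V$, gives $\mathcal W\lesssim\mathcal Y+r\mathcal W$. So (13) holds for $\Phi$ when $r$ is small.

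The rest of Section 5 shows that all $y$-derivatives of $v$ and $v_t$ are continuous. The equation for $\partial_y\Phi$ gives the same for $\Phi$. The equations for $v_{tt}$ and $\partial_t\Phi$ then give all $t$-derivatives. Hence $u$, $\phi$ and $X$ are smooth. ∎

## References

[B] S. Bobkov, *Isoperimetric and analytic inequalities for log-concave probability measures*, Ann. Probab. 27 (1999).

[C] L. Caffarelli, *Interior $W^{2,p}$ estimates for solutions of the Monge–Ampère equation*, Ann. of Math. 131 (1990).

[DS] P. Daskalopoulos, O. Savin, *On Monge–Ampère equations with homogeneous right-hand sides*, Comm. Pure Appl. Math. 62 (2009).

[F] V. S. Fediĭ, *On a criterion for hypoellipticity*, Math. USSR Sb. 14 (1971).

[G] P. Guan, *Regularity of a class of quasilinear degenerate elliptic equations*, Adv. Math. 132 (1997).

[GL] P. Guan, Y. Y. Li, *The Weyl problem with nonnegative Gauss curvature*, J. Differential Geom. 39 (1994).

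[GS] P. Guan, E. Sawyer, *Regularity of subelliptic Monge–Ampère equations in the plane*, Trans. Amer. Math. Soc. 361 (2009).

[GTW] P. Guan, N. Trudinger, X.-J. Wang, *On the Dirichlet problem for degenerate Monge–Ampère equations*, Acta Math. 182 (1999).

[HZ] J. Hong, C. Zuily, *Isometric embedding of the 2-sphere with nonnegative curvature in $\mathbb R^3$*, Math. Z. 219 (1995).

[I] J. Iaia, *Isometric embeddings of surfaces with nonnegative curvature in $\mathbb R^3$*, Duke Math. J. 67 (1992).

[KRSS] L. Korobenko, C. Rios, E. Sawyer, R. Shen, *Regularity for infinitely degenerate inhomogeneous elliptic equations, Part II*, arXiv:1506.09203.

[LS] S. Li, X. Su, *On the degenerate Weyl problem on isometric immersions*, arXiv:2609.28905.

[M] Y. Meyer, *Remarques sur un théorème de J.-M. Bony*, Rend. Circ. Mat. Palermo Suppl. 1 (1981).

[RSW1] C. Rios, E. Sawyer, R. Wheeden, *A higher-dimensional partial Legendre transform, and regularity of degenerate Monge–Ampère equations*, Adv. Math. 193 (2005).

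[RSW2] C. Rios, E. Sawyer, R. Wheeden, *Regularity of subelliptic Monge–Ampère equations*, Adv. Math. 217 (2008).

[RSW3] C. Rios, E. Sawyer, R. Wheeden, *Hypoellipticity for infinitely degenerate quasilinear equations and the Dirichlet problem*, J. Anal. Math. 119 (2013); arXiv:1103.3030.

[S] O. Savin, *Small perturbation solutions for elliptic equations*, Comm. Partial Differential Equations 32 (2007).

[SW] E. Sawyer, R. Wheeden, *Regularity of degenerate Monge–Ampère and prescribed Gaussian curvature equations in two dimensions*, Potential Anal. 24 (2006).
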